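\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\ov}{\overline}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rational Milnor $K$-theory and the reconstruction of fields}
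\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of transcendence degree at least one over $\BQ$, or at least two over a finite field. We prove that the graded algebra $K^M_*(K)\otimes\BQ$ determines the perfect closure of $K$, and that every isomorphism of such algebras is, in degree one, a rational multiple of a field isomorphism. No finite generation is assumed. The bounds on the transcendence degree are sharp. Reconstruction from this algebra was previously known in transcendence degree at least five, by work of Topaz.

The result follows from a classification of the non-degenerate injective maps of multiplicative groups that respect the Steinberg relations. As applications, we classify the rational Milnor $K$-rings of all fields, describe the absolute Galois group of $\BQ$ by linear algebra, and show that the integral Milnor $K$-ring of any field as above determines the field itself.
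\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An idea of Bogomolov \cite{Bo} is that the addition of a sufficiently large field can be recovered from the trace it leaves on the multiplicative group: the Steinberg relations $\{t,1-t\}=0$. With integer coefficients, this was carried out for function fields of dimension at least two by Bogomolov--Tschinkel \cite{BoT} and Cadoret--Pirutka \cite{CP}. Rational coefficients retain less, since they forget roots of unity and divisibility. In this paper we determine exactly which fields can be recovered from Milnor $K$-theory with rational coefficients (cf.~Theorem~\ref{thmA}).

The answer includes function fields of curves over $\ov{\BQ}$ or over a number field, where the arithmetic of the constants takes the place of a second variable. It rests on a rigidity theorem for maps which need not be surjective (cf.~Theorem~\ref{thmS}). It also has consequences for automorphism groups (cf.~Corollary~\ref{corAut}) and for integral Milnor $K$-theory (cf.~Corollary~\ref{corInt}).

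\subsection{Reconstruction of fields}

\subsubsection*{The reconstruction problem}
For a field $K$, put
$$
\CK_*(K)=K^M_*(K)\otimes_\BZ\BQ .
$$
This is the graded $\BQ$-algebra generated by $K^\times_\BQ=K^\times\otimes_\BZ\BQ$ subject to the Steinberg relations. The Kronecker dimension $\delta(K)$ is the transcendence degree of $K$ over its prime field, increased by one if $K$ has characteristic zero. It may be infinite.

There are two limits to what $\CK_*(K)$ can detect. It does not change when $K$ is replaced by its perfect closure $K^\perf$. And if $\delta(K)\leq 1$, then it vanishes in degrees at least two (cf.~Corollary~\ref{K2}). This leaves the following.

\begin{prob}\label{prob}
Let $K$ and $L$ be fields with $\delta(K)\geq 2$. If the graded algebras $\CK_*(K)$ and $\CK_*(L)$ are isomorphic, are $K^\perf$ and $L^\perf$ isomorphic?
\end{prob}

Topaz \cite{To} gave a positive answer when $K$ has transcendence degree at least five over its prime field.

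\subsubsection{The rational Milnor $K$-ring}
A field embedding $\sigma:K\to L^\perf$ induces a linear map $\sigma_*:K^\times_\BQ\to L^\times_\BQ$. We solve Problem~\ref{prob} in all cases, in the following precise form.

\begin{thm}\label{thmA}
Let $K$ and $L$ be fields with $\delta(K)\geq 2$. Let $\psi:K^\times_\BQ\to L^\times_\BQ$ be the degree one part of an isomorphism $\CK_*(K)\simeq\CK_*(L)$ of graded $\BQ$-algebras. Then
$$
\psi=r\cdot\sigma_*
$$
for some $r\in\BQ^\times$ and some field isomorphism $\sigma:K^\perf\to L^\perf$. In characteristic zero the pair $(r,\sigma)$ is unique. In characteristic $p>0$ it is unique up to replacement by $(p^{-j}r,\Frob^j\circ\sigma)$ with $j\in\BZ$.
\end{thm}

\begin{remark}\noindent
\begin{itemize}
\item[(i)] The cases of Problem~\ref{prob} beyond \cite{To} are the transcendence degrees $1,2,3,4$ over $\BQ$ and $2,3,4$ over $\BF_p$. Examples are $\BQ(t)$, $\BF_p(s,t)$ and all their algebraic extensions.
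\item[(ii)] The algebra $\CK_*(K)$ is determined by its part in degrees at most two. By Matsumoto's theorem, the rational Quillen $K$-ring of $K$ therefore also determines $K^\perf$.
\end{itemize}
\end{remark}

\subsubsection*{Classification}
\begin{cor}\label{corCl}
For arbitrary fields $K$ and $L$, the graded algebras $\CK_*(K)$ and $\CK_*(L)$ are isomorphic if and only if $K^\perf\simeq L^\perf$ or $\delta(K)=\delta(L)\leq 1$.
\end{cor}

\subsubsection*{Automorphisms}
\begin{cor}\label{corAut}
Let $K$ be a field with $\delta(K)\geq 2$.
\begin{itemize}
\item[(a)] The group of graded automorphisms of $\CK_*(K)$ is $\BQ^\times\times\Aut(K)$ in characteristic zero, and
$(\BQ^\times\times\Aut(K^\perf))/\langle(p^{-1},\Frob)\rangle$ in characteristic $p>0$.
\item[(b)] The group of graded automorphisms of $\CK_*(\ov{\BQ}(t))$ which fix the classes of $t$ and $1-t$ is $\Gal(\ov{\BQ}/\BQ)$.
\end{itemize}
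\end{cor}

\subsubsection{The integral Milnor $K$-ring}
With integer coefficients the inseparable ambiguity disappears.

\begin{cor}\label{corInt}
Let $K$ and $L$ be fields with $\delta(K)\geq 2$. If the graded rings $K^M_*(K)$ and $K^M_*(L)$ are isomorphic, then $K\simeq L$.
\end{cor}

\subsection{Steinberg maps}

\subsubsection{Setting}
Let $K$ and $L$ be fields, and $\ov{L}$ an algebraic closure of $L$. We write $K^\times_\BQ$ additively. For a linear map $\psi:K^\times_\BQ\to L^\times_\BQ$ and $a\in K^\times$, we abbreviate $\psi(a\otimes 1)$ to $\psi(a)$. We call $\psi$ a \emph{Steinberg map} if
\begin{equation}\label{St}\tag{St}
\{\psi(t),\psi(1-t)\}=0 \ \text{ in $\CK_2(L)$ for all $t\in K\setminus\{0,1\}$.}
\end{equation}
These are exactly the degree one parts of the homomorphisms $\CK_*(K)\to\CK_*(L)$ of graded algebras.

A non-zero $A\in L^\times_\BQ$ has the form $a\otimes r$. Let $\cl(A)$ be the smallest algebraically closed subfield of $\ov{L}$ containing $a$, which depends only on $A$. We consider the non-degeneracy condition
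\begin{equation}\label{nd}\tag{nd}
\text{the image of $\psi$ contains non-zero elements $A$ and $B$ with $\cl(A)\neq\cl(B)$.}
\end{equation}
It holds for $\psi=\sigma_*$ whenever $\delta(K)\geq 2$.

\subsubsection{Rigidity}
All of the above results are deduced from the next theorem.

\begin{thm}\label{thmS}
Let $\psi:K^\times_\BQ\to L^\times_\BQ$ be an injective Steinberg map satisfying \eqref{nd}. Then $\psi=r\cdot\sigma_*$ for some $r\in\BQ^\times$ and some field embedding $\sigma:K\to L^\perf$. The pair $(r,\sigma)$ is unique in the same sense as in Theorem~\ref{thmA}.
\end{thm}

\begin{remark}\noindent
\begin{itemize}
\item[(i)] The condition \eqref{nd} cannot be dropped: if $\delta(L)=1$, then every linear map is a Steinberg map.
\item[(ii)] If $L$ has positive characteristic, then \eqref{nd} just says that the induced map $\CK_2(K)\to\CK_2(L)$ is non-zero (cf.~\S\ref{ss:tame}).
\item[(iii)] The text also contains a version relative to an arbitrary field of constants (cf.~Theorem~\ref{thmG}).
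\end{itemize}
\end{remark}

\subsection{About the proofs}
The main task is to show that, modulo constants,
\begin{equation}\label{goal}
\psi(t)=u\otimes r,\qquad \psi(1-t)=(1-u)\otimes r
\end{equation}
for an element $u$ depending on $t$ and a rational number $r$ independent of $t$. A short computation then shows that $t\mapsto u$ extends to a field embedding.

\subsubsection{The geometric case}
The difference $y-x$ enters the Steinberg relations of both $x/y$ and $(1-x)/(1-y)$. If $\psi(x)$ and $\psi(y)$ are algebraically independent, this gives a functional equation between algebraic functions of two variables. The equation was introduced in \cite{BoT}. We solve it by degeneration, using a valuation which leaves one side unchanged and replaces the other by its first order term. That term is a binomial, which forces \eqref{goal} for $t=x/y$. The argument works in every characteristic and over algebraically closed fields.

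\subsubsection{The arithmetic case}
In transcendence degree one over $\BQ$ there are no two independent elements. Here $\psi(t)$ and $\psi(1-t)$ parametrise a curve $C_t$ over $\ov{\BQ}$. Using tame symbols, we show that $C_t$ passes through $(\psi(c),\psi(1-c))$, up to roots of unity, for all but finitely many rational numbers $c$. We then let $c$ run through the auxiliary sequences $2^n$ and $2^{n^2}$. In an ultrapower of $\ov{\BQ}$, their images are algebraically independent over the elements of bounded height, and these elements absorb the roots of unity. The geometric argument applies there and determines $C_t$. As the auxiliary sequences do not involve $t$, the same $r$ serves for every $t$.

\subsection{Vistas}

\subsubsection{Maps with a kernel}
Specialisation along a valuation gives Steinberg maps which are not injective. The work of Bogomolov--Rovinsky--Tschinkel \cite{BRT} suggests that valuations and Theorem~\ref{thmS} together account for all Steinberg maps with large image. We do not treat such maps here.

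\subsubsection{Degenerate maps}
In characteristic zero, we do not know whether an injective Steinberg map which is non-zero in degree two must satisfy \eqref{nd}. A related question is whether $\ov{\BQ(t)}^\times_\BQ$ has an infinite dimensional subspace, not consisting of constants, on which all symbols vanish.

\subsection{Related results}

\subsubsection*{Integer coefficients}
Bogomolov--Tschinkel \cite{BoT} recover function fields of dimension at least two over algebraically closed fields of characteristic zero from $K_1^M$ and $K_2^M$. Cadoret--Pirutka \cite{CP} treat finitely generated regular extensions of transcendence degree at least two of a perfect field, starting from the multiplicative group modulo constants together with algebraic dependence. They deduce reconstruction from the Milnor $K$-ring when the ground field is finite or algebraically closed. The plan of our geometric case, a functional equation followed by projective geometry, comes from these works, where the equation is analysed by differential methods.

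\subsubsection*{Rational coefficients}
Topaz \cite{To} shows that $\CK_*(K)$ detects algebraic dependence, and then applies theorems of Evans--Hrushovski \cite{EH} and Gismatullin \cite{Gi} on the combinatorial geometry of a field extension. The bound five comes from this last step. Our proof does not use these results.

\subsubsection*{Finite coefficients}
For function fields of dimension at least two over algebraically closed fields, the recent preprints \cite{OA1,OA2} give reconstruction from Milnor $K$-theory modulo a prime. These are different invariants, which vanish in positive degrees when the field itself is algebraically closed.

\subsubsection*{Heights and ultrapowers}
The idea of treating a non-standard algebraic number as a variable goes back at least to Robinson--Roquette \cite{RR}.

\subsection{Structure of the paper}
Part I concerns Steinberg maps. After some preliminaries (cf.~\S\ref{s:pre}), we study pairs of the shape \eqref{goal} and solve the functional equation (cf.~\S\ref{s:std}). We then treat the geometric case (cf.~\S\ref{s:geo}) and the arithmetic case (cf.~\S\ref{s:ar}). Part II combines the two cases to prove Theorem~\ref{thmS} (cf.~\S\ref{s:rig}), and deduces the remaining results (cf.~\S\ref{s:app}).

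\part{Steinberg maps}

\section{Notation and preliminaries}\label{s:pre}
This section fixes notation and states the classical facts on which the proofs depend.

\subsection{Some notation}
Let $\Omega\subset\BF$ be algebraically closed fields. Let $p$ be their characteristic exponent, so that $p=1$ in characteristic zero. For an algebraically closed intermediate field $E$, put
$$
V(E)=E^\times/\Omega^\times,\qquad V=V(\BF).
$$
These groups are uniquely divisible. We regard them as $\BQ$-vector spaces, written additively, and denote the class of $a$ by $[a]$.

For $A=[a]\in V$, let $\cl(A)$ be the algebraic closure of $\Omega(a)$ in $\BF$. A \emph{curve field} is a field of the form $\cl(A)$ with $A\neq0$. Two non-zero classes $A$ and $B$ are \emph{algebraically independent} if their representatives are so over $\Omega$, that is, if $\cl(A)\neq\cl(B)$.

\subsection{Valuations}
All valuations take values in $\BQ$ and are trivial on $\Omega$. They therefore define linear forms on $V$. We use the following standard facts (cf.~\cite[Chs.~2--3]{EP}).
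\begin{itemize}
\item[(V1)] A valuation of an intermediate field extends to $\BF$. If $b$ is transcendental over an intermediate field $E$ and $\varepsilon\in\BQ^\times$, then $E(b)$ has a unique valuation which is trivial on $E$ and takes the value $\varepsilon$ at $b$. Its residue field is $E$.
\item[(V2)] The extensions of a valuation to an algebraic closure are all conjugate. Their residue fields are algebraic closures of the original residue field. The trivial valuation has only the trivial extension.
\item[(V3)] A non-trivial valuation of a curve field has residue field $\Omega$.
\end{itemize}
By (V1), an element of $V(E)$ killed by every valuation of $E$ is zero.

\subsection{Tame symbols}\label{ss:tame}
In this subsection $\Omega$ is the algebraic closure of the prime field. The space $\BF^\times_\BQ$ is the quotient of $\BF^\times$ by the roots of unity. It maps onto $V$ with kernel $\Omega^\times_\BQ$, whose elements we call \emph{constants}. For $A\in\BF^\times_\BQ$ we define $\cl(A)$ through its image in $V$, in agreement with the introduction.

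Let $w$ be a valuation of $\BF$ with residue field $\BF_w$. Reduction of units gives a linear map $\res$ from the kernel of $w$ on $\BF^\times_\BQ$ to $(\BF_w)^\times_\BQ$.

\begin{lem}\label{tame}
Let $A,B\in\BF^\times_\BQ$ satisfy $\{A,B\}=0$ in $\CK_2(\BF)$.
\begin{itemize}
\item[(i)] For every valuation $w$ of $\BF$ we have $\res(w(A)B-w(B)A)=0$.
\item[(ii)] If $A$ and $B$ are non-zero, then $\cl(A)=\cl(B)$.
\end{itemize}
\end{lem}

\begin{proof}
The expression in (i) is bilinear, so it is enough to see that it vanishes on the classes of $a$ and $1-a$. This is clear if both are units. If one has positive valuation, then the other has residue $1$. If $w(a)<0$, then $w(1-a)=w(a)$ and $(1-a)/a$ has residue $-1$.

For (ii), suppose by symmetry that $\cl(B)\not\subset\cl(A)$. By (V1) there is a valuation $w$ which is trivial on $\cl(A)$ and has $w(B)=1$. Part (i) gives $\res(A)=0$. Since $\cl(A)$ embeds in $\BF_w$, this means $A=0$.
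\end{proof}

\begin{thm}[Garland \cite{Ga}, Bass--Tate \cite{BaT}]\label{GBT}
The group $K_2^M$ of a global field is torsion.
\end{thm}

\begin{cor}\label{K2}
For a field $K$, we have $\CK_2(K)=0$ if and only if $\delta(K)\leq1$.
\end{cor}

\begin{proof}
If $\delta(K)\leq1$, then every finitely generated subfield of $K$ is finite or global, and Theorem~\ref{GBT} applies. If $\delta(K)\geq2$, then $K^\times_\BQ$ contains non-zero elements $A,B$ with $\cl(A)\neq\cl(B)$: take the classes of $2$ and of a transcendental element in characteristic zero, and of two algebraically independent elements otherwise. Then $\{A,B\}\neq0$ by Lemma~\ref{tame}(ii).
\end{proof}

\subsection{Heights}\label{ss:ht}
Let $h$ be the absolute logarithmic Weil height on $\ov{\BQ}$ (cf.~\cite[\S\S1.5--1.6]{BG}). It satisfies
$$
h(\alpha\beta)\leq h(\alpha)+h(\beta),\qquad h(\alpha+\beta)\leq h(\alpha)+h(\beta)+\log2,\qquad h(\alpha^n)=|n|\,h(\alpha).
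$$
A root of $T^d+a_1T^{d-1}+\dots+a_d$ has height at most $\sum_i h(a_i)+\log 2$. By Kronecker's theorem, a non-zero algebraic number has height zero if and only if it is a root of unity.

\section{Standard pairs}\label{s:std}
In this section $\Omega\subset\BF$ are arbitrary algebraically closed fields. We give a criterion for a pair of classes to have the shape \eqref{goal}, and explain how such pairs produce a field embedding.

\subsection{The exponent}

\begin{defn}
Let $r\in\BQ^\times$. A pair $(A,B)\in V^2$ is \emph{$r$-standard} if there is $u\in\BF\setminus\Omega$ with
$$
A=r[u],\qquad B=r[1-u].
$$
\end{defn}

Replacing $u$ by $u^{p^{-j}}$ shows that an $r$-standard pair is $p^jr$-standard for every $j\in\BZ$.

Let $w$ be a non-trivial valuation of a curve field $E$, and let $B\in V(E)$ be non-zero with $w(B)=0$. By (V3), $B$ has a unique representative $b$ with residue $1$. Put
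$$
\kappa_w(B)=w(b-1)>0 .
$$
If $n=p^jn'$ is a non-zero integer with $n'$ invertible in $\Omega$, then $w(b^n-1)=p^jw(b-1)$. Hence
\begin{equation}\label{kappa}
\kappa_w(rB)\in p^\BZ\cdot\kappa_w(B)\quad\text{for all $r\in\BQ^\times$.}
\end{equation}

\begin{lem}\label{uniq}
Let $(A,B)$ be an $r$-standard pair.
\begin{itemize}
\item[(i)] For given $r$, the element $u$ is unique.
\item[(ii)] There is a valuation $w$ of $\cl(A)$ with $w(A)\neq0$ and $w(B)=0$, and any such $w$ satisfies
$$
r\in p^\BZ\cdot w(A)/\kappa_w(B).
$$
In particular, the pair determines the class of $r$ in $\BQ^\times/p^\BZ$.
\end{itemize}
\end{lem}

\begin{proof}
Another choice would be $cu$, with $1-cu=c'(1-u)$ and $c,c'\in\Omega^\times$. As $u\notin\Omega$, this forces $c=c'=1$.

For (ii), a valuation with $w(u)=1$ has the required properties. Conversely, $w(u)\neq0$ and $w(1-u)=0$ imply $w(u)>0$. Then $\kappa_w([1-u])=w(u)=w(A)/r$, and we apply \eqref{kappa}.
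\end{proof}

We call the class of $r$ in $\BQ^\times/p^\BZ$ the \emph{exponent} of the pair.

\subsection{Curves in the torus}
Let $\Lambda\subset\BG_m^2$ be the curve $S+T=1$. For a non-zero integer $n$, let $e_n$ be the $n$th power map of $\BG_m^2$, which is a finite morphism. Write $r=m/n$ in lowest terms with $n>0$. An irreducible closed curve $C\subset\BG_m^2$ over $\Omega$ is \emph{of type $r$} if $e_n(C)$ is a translate of $e_m(\Lambda)$.

\begin{lem}\label{type}\noindent
\begin{itemize}
\item[(i)] Let $(\alpha,\beta)\in C(\BF)$ with $\alpha\notin\Omega$. Then $([\alpha],[\beta])$ is $r$-standard if and only if $C$ is of type $r$.
\item[(ii)] Whether $C$ is of type $r$ is unaffected by base change to a larger algebraically closed field.
\end{itemize}
\end{lem}

\begin{proof}
The pair is $r$-standard if and only if $(\alpha^n,\beta^n)=(\lambda u^m,\lambda'(1-u)^m)$ for some $\lambda,\lambda'\in\Omega^\times$ and $u\in\BF\setminus\{0,1\}$. This says that the generic point $(\alpha^n,\beta^n)$ of $e_n(C)$ lies on a translate of $e_m(\Lambda)$ defined over $\Omega$. Both curves are irreducible, which proves (i).

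The translations carrying $e_m(\Lambda)$ into $e_n(C)$ form a closed subscheme of $\BG_m^2$ defined over $\Omega$. Part (ii) follows from the Nullstellensatz.
\end{proof}

\subsection{The functional equation}
The model for the next proposition is
$$
X=[x],\quad P=[1-x],\quad Y=[y],\quad Q=[1-y],\quad Z=[y-x].
$$

\begin{prop}\label{FE}
Let $X,P,Y,Q,Z\in V$ satisfy the following.
\begin{itemize}
\item[(a)] $X$ and $Y$ are non-zero and algebraically independent, and $X\neq P$.
\item[(b)] $\cl(P)=\cl(X)$, $\cl(Q)=\cl(Y)$, $\cl(Z-Y)=\cl(X-Y)$ and $\cl(Z-Q)=\cl(P-Q)$.
\item[(c)] Each of the pairs $(X-Y,Z-Y)$ and $(P-Q,Z-Q)$ is linearly independent over $\BQ$.
\end{itemize}
Then $(X-Y,Z-Y)$ is $r$-standard for some $r\in\BQ^\times$. If $(X,P)$ is also a standard pair, then the two pairs have the same exponent.
\end{prop}

\begin{proof}
Choose representatives $x,y$ of $X,Y$. All five classes lie in the algebraic closure of $\Omega(x,y)$, so we may assume that this is $\BF$. Put
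$$
E_1=\cl(X),\quad E_2=\cl(Y),\quad E_3=\cl(X-Y),\quad E_4=\cl(P-Q).
$$

\vskip2mm
\noindent{\it Step 1: initial terms.}
Call a pair $(w_1,w_2)$ of valuations of $E_1$ and $E_2$ \emph{matched} if $w_1(X)=w_2(Y)\neq0$. Fix such a pair, with common value $\varepsilon$. We claim that there is a valuation $w$ of $\BF$ which extends $w_1$ and $w_2$ and is trivial on $E_3$.

Take the valuation of $\Omega(x,y)$ which is trivial on $\Omega(x/y)$ and has value $\varepsilon$ at $y$, and extend it to a valuation $w'$ of $\BF$. By (V1), $w'$ agrees with $w_1$ on $\Omega(x)$ and with $w_2$ on $\Omega(y)$. By (V2), there are $\tau_1\in\Aut(E_1/\Omega(x))$ and $\tau_2\in\Aut(E_2/\Omega(y))$ with $w_i=w'\circ\tau_i$. The fields $E_1$ and $E_2$ are algebraically independent over the algebraically closed field $\Omega$, hence linearly disjoint over it. So $\tau_1$ and $\tau_2$ extend to a common automorphism $\tau$ of $\BF$, and $w=w'\circ\tau$ proves the claim.

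By (V1) and (V2), $E_3$ maps isomorphically onto the residue field of $w$. Reduction therefore gives a linear map $\res$ from the kernel of $w$ on $V$ to $V(E_3)$. Define a linear map $\ini:V\to V$ by
$$
\ini(A)=\frac{w(A)}{\varepsilon}\,Y+\res\Big(A-\frac{w(A)}{\varepsilon}\,Y\Big).
$$
It is the identity on $\BQ Y+V(E_3)$, and so fixes $X$, $Y$ and $Z$.

Let $E$ be a curve field on which $w$ is non-trivial. By (V3), $\ini$ kills the elements of $V(E)$ of valuation zero. Thus
\begin{equation}\label{prop}
\ini(A)=\frac{w(A)}{w(A_0)}\,\ini(A_0)\quad\text{for $A,A_0\in V(E)$ with $w(A_0)\neq0$.}
\end{equation}
We also note that
\begin{equation}\label{nonmon}
Z\notin\BQ X+\BQ Y .
\end{equation}
Otherwise $w(Z-Y)=0$ would give $Z-Y\in\BQ(X-Y)$, contrary to (c).

\vskip2mm
\noindent{\it Step 2: the slope of a matched pair.}
Put $m=w_1(P)/\varepsilon$ and $n=w_2(Q)/\varepsilon$. By \eqref{prop} we have $\ini(P)=mX$ and $\ini(Q)=nY$. Hence
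\begin{equation}\label{Zin}
\ini(P-Q)=mX-nY,\qquad Z=nY+\ini(Z-Q).
\end{equation}
If $m\neq n$, then $w(P-Q)\neq0$. Applying \eqref{prop} to $E_4$ shows that $\ini(Z-Q)$ is a multiple of $mX-nY$, which contradicts \eqref{nonmon}. So $m=n$. We call this number the \emph{slope} of $(w_1,w_2)$.

Suppose that $m\neq0$. Then $w(P-Q)=0$ and $\ini(P-Q)\neq0$, so $w$ is trivial on $E_4$ by \eqref{prop}. This gives $m\varepsilon=w(Q)=w(Z)=w(Y)=\varepsilon$. The slope is therefore $0$ or $1$.

The hypotheses are symmetric under the exchange of $(X,Y)$ and $(P,Q)$. After this exchange, the equality $m=n$ says that, for any valuations $w_1$ of $E_1$ and $w_2$ of $E_2$,
\begin{equation}\label{sym}
w_1(P)=w_2(Q)\neq0\implies w_1(X)=w_2(Y).
\end{equation}

\vskip2mm
\noindent{\it Step 3: some matched pair has slope zero.}
As $X\neq P$, there is a valuation $v$ of $E_1$ with $v(X)\neq v(P)$. If $v(X)\neq0$, complete $v$ to a matched pair using (V1). Its slope is not $1$, so it is $0$.

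If $v(X)=0$, then $v(P)\neq0$. Choose a matched pair $(w_1,w_2)$ with common value $v(P)$. If its slope were $1$, we would have $w_2(Q)=v(P)$. Then \eqref{sym}, applied to $v$ and $w_2$, would give $v(X)=w_2(Y)\neq0$. So the slope is again $0$.

\vskip2mm
\noindent{\it Step 4: the first order term.}
Take a matched pair of slope zero, and $w$ as in Step 1. Let $\pi\in E_1$ and $\rho\in E_2$ be the representatives of $P$ and $Q$ with residue $1$. The element $(\pi-\rho)/\rho=\pi/\rho-1$ of $E_4$ is non-zero and has positive valuation. Moreover $\ini(Q)=0$ and $w(Z-Q)=\varepsilon$. So \eqref{prop} and \eqref{Zin} give
\begin{equation}\label{Zfirst}
Z=\frac{\varepsilon}{w(\pi-\rho)}\,\ini([\pi-\rho]).
\end{equation}
If $w(\pi-1)\neq w(\rho-1)$, then $\ini([\pi-\rho])$ equals $\ini([\pi-1])\in\BQ X$ or $\ini([\rho-1])\in\BQ Y$. This contradicts \eqref{nonmon}. Hence $w(\pi-1)=w(\rho-1)$, and we write this value as $\varepsilon/r$ with $r\in\BQ^\times$.

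Let $u\in E_3$ be the residue of the unit $s=(\pi-1)/(\rho-1)$. By \eqref{prop},
$$
[u]=\ini([s])=r^{-1}(X-Y).
$$
In particular $u\notin\Omega$, so $s-1$ is a unit with residue $u-1$. From $\pi-\rho=(\rho-1)(s-1)$ we obtain
$$
w(\pi-\rho)=\varepsilon/r,\qquad \ini([\pi-\rho])=r^{-1}Y+[1-u].
$$
Now \eqref{Zfirst} reads $Z-Y=r[1-u]$, and so $(X-Y,Z-Y)$ is $r$-standard.

Finally $r=w_1(X)/\kappa_{w_1}(P)$ by construction. The last assertion thus follows from Lemma~\ref{uniq}(ii).
\end{proof}

\subsection{From standard pairs to embeddings}
The following is a variant of the fundamental theorem of projective geometry, for which we give a direct proof.

\begin{prop}\label{emb}
Let $K$ be a field and $\varphi:K^\times\to V$ a non-zero homomorphism. Suppose that $(\varphi(t),\varphi(1-t))$ is $1$-standard whenever $\varphi(t)\neq0$. Then there is a field embedding $\sigma:K\to\BF$ with $\varphi(a)=[\sigma(a)]$ for all $a\in K^\times$.
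\end{prop}

\begin{proof}
Put $\Sigma=\{t\in K^\times:\varphi(t)\neq0\}$. For $t\in\Sigma$, Lemma~\ref{uniq}(i) provides a unique $\sigma(t)\in\BF\setminus\Omega$ with $\varphi(t)=[\sigma(t)]$ and $\varphi(1-t)=[1-\sigma(t)]$. Consequently
\begin{equation}\label{onem}
t\in\Sigma\implies 1-t\in\Sigma\ \text{ and }\ \sigma(1-t)=1-\sigma(t).
\end{equation}
Note also that $\varphi(-1)=0$, as $V$ is torsion-free.

\vskip2mm
\noindent{\it Step 1: generic multiplicativity.}
Let $x,y\in\Sigma$ be such that $1,\sigma(x),\sigma(y)$ are linearly independent over $\Omega$. Then $y/x$ and $(1-y)/(1-x)$ lie in $\Sigma$, and
$$
\sigma\Big(\frac yx\Big)=c\,\frac{\sigma(y)}{\sigma(x)},\qquad
\sigma\Big(\frac{1-y}{1-x}\Big)=c'\,\frac{1-\sigma(y)}{1-\sigma(x)}
$$
for some $c,c'\in\Omega^\times$. Apply $\varphi$ to the identity
$$
x\Big(1-\frac yx\Big)=-(1-x)\Big(1-\frac{1-y}{1-x}\Big).
$$
We find $c''\in\Omega^\times$ with
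$$
\sigma(x)-c\,\sigma(y)=c''\big(1-c'-\sigma(x)+c'\sigma(y)\big).
$$
Comparing coefficients gives $c'=1$, $c''=-1$ and $c=1$. Thus $\sigma(y)=\sigma(x)\sigma(y/x)$.

\vskip2mm
\noindent{\it Step 2: multiplicativity.}
Fix $t\in\Sigma$. Let $x\in\Sigma$ and $z\in K^\times$. For large $n$, both $zt^n$ and $xzt^n$ lie in $\Sigma$. If $b$ represents $\varphi(xz)$, then $\sigma(xzt^n)\in\Omega^\times\cdot b\,\sigma(t)^n$. These elements are linearly independent over $\Omega$, so at most two of them lie in $\Omega+\Omega\,\sigma(x)$. By Step 1,
\begin{equation}\label{mult}
\sigma(xzt^n)=\sigma(x)\,\sigma(zt^n)\quad\text{for all sufficiently large $n$.}
\end{equation}
An element $x\in K^\times\setminus\Sigma$ is the product of $xt\in\Sigma$ and $t^{-1}\in\Sigma$. Put $\sigma(x)=\sigma(xt)\sigma(t^{-1})$ for such $x$. Two applications of \eqref{mult} show that it now holds for all $x,z\in K^\times$. It follows that $\sigma:K^\times\to\BF^\times$ is a homomorphism. It lifts $\varphi$ by construction. Put $\sigma(0)=0$.

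\vskip2mm
\noindent{\it Step 3: additivity.}
Applying $\sigma$ to $1-t^{-1}=-(1-t)/t$ and using \eqref{onem} gives $\sigma(-1)=-1$. Then \eqref{onem} shows that $\sigma(a+b)=\sigma(a)+\sigma(b)$ whenever $a/b\in\Sigma$. This equality is also clear when one of $a$, $b$, $a+b$ is zero.

In the remaining case $a/b\notin\Sigma$, and hence $(a+b)/b\notin\Sigma$ by \eqref{onem}. Put $d=bt$. The ratios $d/b$, $a/(b+d)$ and $(a+b)/d$ all lie in $\Sigma$. Therefore
$$
\sigma(a+b)+\sigma(d)=\sigma(a+b+d)=\sigma(a)+\sigma(b+d)=\sigma(a)+\sigma(b)+\sigma(d).
$$
So $\sigma$ is additive.
\end{proof}

\section{Steinberg maps: the geometric case}\label{s:geo}
In this section we treat maps whose image contains two algebraically independent elements. The fields $\Omega\subset\BF$ are still arbitrary algebraically closed fields.

\begin{thm}\label{thmG}
Let $k$ be a relatively algebraically closed subfield of a field $K$, and $\varphi:K^\times\to V$ a homomorphism with kernel $k^\times$. Suppose that
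\begin{itemize}
\item[(a)] $\cl(\varphi(t))=\cl(\varphi(1-t))$ for all $t\in K\setminus k$, and
\item[(b)] the image of $\varphi$ contains two algebraically independent elements.
\end{itemize}
Then there are $r\in\BQ^\times$ and a field embedding $\sigma:K\to\BF$ with $\varphi(a)=r[\sigma(a)]$ for all $a\in K^\times$.
\end{thm}

\begin{proof}
Every $t\in K\setminus k$ is transcendental over $k$. So $\varphi(t)$ and $\varphi(1-t)$ are linearly independent over $\BQ$.

Let $x,y\in K\setminus k$ have algebraically independent images, and put
$$
X=\varphi(x),\quad P=\varphi(1-x),\quad Y=\varphi(y),\quad Q=\varphi(1-y),\quad Z=\varphi(y-x).
$$
The pairs $(X,P)$, $(Y,Q)$, $(X-Y,Z-Y)$ and $(P-Q,Z-Q)$ equal $(\varphi(t),\varphi(1-t))$ for
$$
t=x,\qquad t=y,\qquad t=\frac xy,\qquad t=\frac{1-x}{1-y},
$$
respectively. None of these four elements lies in $k$; for the last one, note that $\cl(P)\neq\cl(Q)$ by (a). Hence Proposition~\ref{FE} applies, and the pair attached to $x/y$ is standard.

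Given $t\in K\setminus k$, use (b) to choose $y$ with $\varphi(y)$ algebraically independent of $\varphi(t)$, and take $x=ty$. This shows that $(\varphi(t),\varphi(1-t))$ is standard for every $t\in K\setminus k$. Let $r(t)\in\BQ^\times/p^\BZ$ be its exponent.

If $\varphi(t)$ and $\varphi(x)$ are algebraically independent, then the last assertion of Proposition~\ref{FE}, with $y=x/t$, gives $r(t)=r(x)$. Choose $a,b$ with algebraically independent images. The fields $\cl(\varphi(a))$, $\cl(\varphi(b))$ and $\cl(\varphi(ab))$ are distinct. So for any $t,t'\in K\setminus k$, one of $a$, $b$, $ab$ has image independent of both $\varphi(t)$ and $\varphi(t')$. It follows that $r(t)$ does not depend on $t$.

Let $r\in\BQ^\times$ represent this common class. Proposition~\ref{emb} applies to $r^{-1}\varphi$.
\end{proof}

\section{Steinberg maps: the arithmetic case}\label{s:ar}
In this section we treat maps whose image contains both a non-zero constant and a non-constant element. Here $\BF$ has characteristic zero and $\Omega=\ov{\BQ}$.

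\subsection{Result}
Let $K$ be a field of any characteristic and $\psi:K^\times_\BQ\to\BF^\times_\BQ$ an injective Steinberg map. Let $\varphi:K^\times\to V$ be the induced homomorphism.

\begin{thm}\label{thmAr}
Suppose that $k=\ker(\varphi)\cup\{0\}$ is a proper subfield of $K$, and that $k^\times$ is not a torsion group. Then $\psi=r\cdot\sigma_*$ for some $r\in\BQ^\times$ and some field embedding $\sigma:K\to\BF$.
\end{thm}

We keep these hypotheses for the rest of the section. Choose $c_0\in k^\times$ of infinite order, taking $c_0=2$ if $K$ has characteristic zero. Let $k_0\subset k$ be the subfield generated by $c_0$. It is either $\BQ$ or a rational function field over a finite prime field, and it has finitely many roots of unity.

Call $c\in k_0\setminus\{0,1\}$ \emph{generic} if $c$ and $1-c$ are multiplicatively independent. All but finitely many $c$ are generic. Indeed, in the function field case the exceptions are the constants. In $\BQ$ they are $-1$, $2$ and $1/2$: for $c=a/b$ in lowest terms, a dependence forces two of the pairwise coprime integers $a$, $b$, $b-a$ to be units.

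\subsection{The curves $C_t$}
Let $t\in K\setminus k$. Choose $u_0,u_1\in\BF^\times$ representing $\psi(t)$ and $\psi(1-t)$. They are transcendental, and they are algebraically dependent by Lemma~\ref{tame}(ii). Let
$$
C_t\subset\BG_m^2
$$
be the irreducible closed curve over $\ov{\BQ}$ with generic point $(u_0,u_1)$. Both of its projections are non-constant.

\begin{lem}\label{points}\noindent
\begin{itemize}
\item[(i)] For all but finitely many $c\in k_0$, there is a point $(\alpha,\beta)\in C_t(\ov{\BQ})$ with $\alpha\otimes1=\psi(c)$ and $\beta\otimes1=\psi(1-c)$.
\item[(ii)] No monomial $S^mT^n$ with $(m,n)\neq(0,0)$ is constant on $C_t$.
\end{itemize}
\end{lem}

\begin{proof}
For $c\in k_0$ put $Y_c=\psi(t-c)$. Since $k$ is a field, $Y_c$ is non-constant, and so is $Y_c-Y_{c'}$ for $c\neq c'$. The relation \eqref{St} for $(t-c)/(c'-c)$ reads
\begin{equation}\label{cc}
\{Y_c-\psi(c-c'),\,Y_{c'}-\psi(c-c')\}=0 .
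\end{equation}
Here $\psi(c-c')$ is a constant. By Lemma~\ref{tame}(ii), the curve field $E=\cl(Y_c)$ does not depend on $c$.

Let $w$ be a non-trivial valuation of $E$, and choose $\Pi\in E^\times_\BQ$ with $w(\Pi)=1$. By (V3), the formula $\lc(A)=\res(A-w(A)\Pi)$ defines a linear map $E^\times_\BQ\to\ov{\BQ}^\times_\BQ$ which is the identity on constants. Extending $w$ to $\BF$ and applying Lemma~\ref{tame}(i), we see that $\{A,B\}=0$ implies $w(A)\lc(B)=w(B)\lc(A)$.

Put $a_c=w(Y_c)$ and $b_c=\lc(Y_c)$. Let $c$ be generic, and put $\gamma=\psi(c)$ and $\gamma'=\psi(1-c)$. The relations \eqref{cc} for the pairs $(0,1)$, $(c,0)$ and $(c,1)$ give
\begin{equation}\label{three}
a_0b_1=a_1b_0,\qquad a_c(b_0-\gamma)=a_0(b_c-\gamma),\qquad a_c(b_1-\gamma')=a_1(b_c-\gamma').
\end{equation}
Multiply the second equation by $a_1$ and the third by $a_0$, and subtract. In view of the first, the result is
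$$
a_1(a_0-a_c)\,\gamma=a_0(a_1-a_c)\,\gamma' .
$$
As $\psi$ is injective, $\gamma$ and $\gamma'$ are linearly independent, so both coefficients vanish. Thus $a_c=a_0$ if $a_1\neq0$, and $a_c=a_1$ if $a_0\neq0$. In particular,
\begin{equation}\label{indep}
\text{if $(a_0,a_1)\neq(0,0)$, then $a_c$ is the same for all generic $c$.}
\end{equation}

Call a generic $c$ \emph{visible} if there is a valuation $w$ with $a_0=a_1=0$ and $a_c\neq0$. For such $w$, the equations \eqref{three} give $b_0=\gamma$ and $b_1=\gamma'$. The residues of $u_0$ and $u_1$ then form a point as in (i).

If $c$ and $c'$ are generic and neither is visible, then $w(Y_c)=w(Y_{c'})$ for every $w$. This follows from \eqref{indep} when $(a_0,a_1)\neq(0,0)$, and both sides vanish otherwise. So $Y_c-Y_{c'}$ is constant, and $c=c'$. Hence at most one generic $c$ is not visible, which proves (i).

Suppose that $S^mT^n$ is constant on $C_t$. By (i), $\psi(c^m(1-c)^n)$ takes one value for all but finitely many $c\in k_0$. Since $\psi$ is injective and $k_0$ has finitely many roots of unity, $c^m(1-c)^n$ takes only finitely many values on the infinite field $k_0$. This forces $m=n=0$.
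\end{proof}

\subsection{An auxiliary field}
Fix a non-principal ultrafilter on the set of integers $n\geq2$, and let $\BF^*$ be the corresponding ultrapower of $\ov{\BQ}$. It is algebraically closed. For $j\in\{0,1\}$, let $\Omega_j\subset\BF^*$ consist of the elements represented by a sequence $(\alpha_n)$ with $h(\alpha_n)=O(n^j)$. By \S\ref{ss:ht},
$$
\ov{\BQ}\subset\Omega_0\subset\Omega_1\subset\BF^*
$$
are algebraically closed fields, and $\Omega_0$ contains every sequence of roots of unity. In this subsection and the next, the notions of \S\ref{s:std} are applied to $\Omega_0\subset\BF^*$ and to the space
$$
V^*=(\BF^*)^\times/\Omega_0^\times .
$$

For a sequence $z=(z_n)$ in $k_0^\times$, choose $\alpha_n\in\ov{\BQ}^\times$ representing $\psi(z_n)$. Let $\Psi(z)\in V^*$ be the class of $(\alpha_n)$. It does not depend on the choices, and $\Psi$ is a homomorphism. Call a sequence in $k_0\setminus\{0,1\}$ \emph{wandering} if it takes each value only finitely often.

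\begin{lem}\label{wander}
Let $z$ be a wandering sequence with $\Psi(z)\neq0$.
\begin{itemize}
\item[(i)] The classes $\Psi(z)$ and $\Psi(1-z)$ are linearly independent, and $\cl(\Psi(z))=\cl(\Psi(1-z))$.
\item[(ii)] If $(\Psi(z),\Psi(1-z))$ is $r$-standard, then $C_t$ is of type $r$ for every $t\in K\setminus k$.
\end{itemize}
\end{lem}

\begin{proof}
Let $t\in K\setminus k$. Lemma~\ref{points}(i) applies to $z_n$ for all but finitely many $n$. It gives a point $(\alpha,\beta)\in C_t(\BF^*)$ with $[\alpha]=\Psi(z)$ and $[\beta]=\Psi(1-z)$. As $\alpha\notin\Omega_0$, this is a generic point of $C_t$ over $\Omega_0$. Part (i) follows from Lemma~\ref{points}(ii), and part (ii) from Lemma~\ref{type}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmAr}}

\begin{proof}
Consider the sequences $x_n=c_0^{\,n}$ and $y_n=c_0^{\,n^2}$ for $n\geq2$. The four sequences
\begin{equation}\label{four}
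x,\qquad y,\qquad \frac xy,\qquad \frac{1-x}{1-y}
\end{equation}
are wandering. This is seen from their absolute values when $k_0=\BQ$, and from their degrees in $c_0$ otherwise. Put
$$
X=\Psi(x),\quad P=\Psi(1-x),\quad Y=\Psi(y),\quad Q=\Psi(1-y),\quad Z=\Psi(y-x).
$$

Let $\gamma_0\in\ov{\BQ}^\times$ represent $\psi(c_0)$. It is not a root of unity, as $\psi$ is injective, and so $h(\gamma_0)>0$. The sequence $(\gamma_0^{\,n})$ therefore lies in $\Omega_1$ but not in $\Omega_0$, and $(\gamma_0^{\,n^2})$ does not lie in $\Omega_1$. Since $\Omega_0$ and $\Omega_1$ are algebraically closed, $X$ and $Y$ are non-zero and algebraically independent.

By Lemma~\ref{wander}(i) we have $X\neq P$, $\cl(P)=\cl(X)$ and $\cl(Q)=\cl(Y)$. In particular $X-Y$ and $P-Q$ are non-zero. So the same lemma applies to the last two sequences in \eqref{four}, whose pairs are $(X-Y,Z-Y)$ and $(P-Q,Z-Q)$. All the hypotheses of Proposition~\ref{FE} now hold in $V^*$. Hence $(\Psi(x/y),\Psi(1-x/y))$ is $r$-standard for some $r\in\BQ^\times$.

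By Lemma~\ref{wander}(ii), the curve $C_t$ is of type $r$ for every $t\in K\setminus k$. We return to $\ov{\BQ}\subset\BF$. Lemma~\ref{type}(i) shows that $(\varphi(t),\varphi(1-t))$ is $r$-standard for all such $t$. Proposition~\ref{emb}, applied to $r^{-1}\varphi$, gives an embedding $\sigma:K\to\BF$ such that
$$
\eta=\psi-r\cdot\sigma_*
$$
takes values in the constants.

It remains to show that $\eta=0$. Let $t\in K\setminus k$. Then $\sigma(t)$ is transcendental, so there is a valuation $w$ of $\BF$ with $w(1-\sigma(t))=1$. We have
$$
w(\psi(t))=0,\qquad \res(\psi(t))=\eta(t),\qquad w(\psi(1-t))=r .
$$
By \eqref{St} and Lemma~\ref{tame}(i), $\eta(t)=0$. Since $K\setminus k$ generates $K^\times$, the theorem follows.
\end{proof}

\part{Reconstruction and applications}

\section{Rigidity of Steinberg maps}\label{s:rig}
In this section we prove Theorem~\ref{thmS}. Let $\BF=\ov{L}$, and let $\Omega$ be the algebraic closure of the prime field in $\BF$. As $L^\times_\BQ\subset\BF^\times_\BQ$, we may view $\psi$ as an injective Steinberg map to $\BF^\times_\BQ$. Let $\varphi:K^\times\to V$ be the induced homomorphism, and put $k=\ker(\varphi)\cup\{0\}$.

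\subsection{The field of constants}
Let $k_1\subset K$ be the subfield of elements algebraic over the prime field. For $t\in K\setminus k_1$, both $\psi(t)$ and $\psi(1-t)$ are non-zero. So Lemma~\ref{tame}(ii) gives
\begin{equation}\label{same}
\cl(\psi(t))=\cl(\psi(1-t)).
\end{equation}

\begin{lem}\label{const}
The set $k$ is a proper subfield of $K$ containing $k_1$.
\end{lem}

\begin{proof}
We first show that $k_1\subset k$. This is clear if $K$ has positive characteristic, since $k_1^\times$ is then torsion.

Suppose that $K$ has characteristic zero, and put $E_0=\cl(\psi(2))$. If $a\in k_1^\times$ has infinite order, then $\{2,a\}=0$ in $\CK_2(K)$ by Theorem~\ref{GBT}. Hence $\cl(\psi(a))=E_0$ by Lemma~\ref{tame}(ii).

Next let $t\in K\setminus k_1$, and put $E=\cl(\psi(t))$ and $s=(1+t)/(1-t)$. By \eqref{same} for $t$ and $-t$, the elements $\psi(1-t)$, $\psi(1+t)$ and $\psi(s)$ lie in $E^\times_\BQ$. By \eqref{same} for $s$, so does $\psi(1-s)$. Since $1-s=-2t/(1-t)$, we get $E_0\subset E$.

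Thus $E_0\subset\cl(A)$ for every non-zero $A$ in the image of $\psi$. Each $\cl(A)$ is either $\Omega$ or a curve field, so \eqref{nd} forces $E_0=\Omega$. This proves $k_1\subset k$.

In any characteristic, \eqref{same} now shows that $k$ is stable under $t\mapsto1-t$. As $k\setminus\{0\}$ is a group containing $-1$, it follows that $k$ is a field. It is proper by \eqref{nd}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmS}}

\begin{proof}
\noindent{\it Existence over $\BF$.}
Suppose first that $k^\times$ is torsion. Then $K$ has positive characteristic and $k=k_1$. Every non-zero element in the image of $\psi$ is non-constant. So \eqref{same} and \eqref{nd} give the hypotheses of Theorem~\ref{thmG}, and $\varphi=r[\sigma]$ for an embedding $\sigma:K\to\BF$. In particular $\BF$ has positive characteristic. Hence $\BF^\times_\BQ=V$ and $\psi=r\cdot\sigma_*$.

If $k^\times$ is not torsion, then $\Omega^\times_\BQ\neq0$ because $\psi$ is injective. So $\BF$ has characteristic zero, and Theorem~\ref{thmAr} gives $\psi=r\cdot\sigma_*$ for an embedding $\sigma:K\to\BF$.

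\vskip2mm
\noindent{\it Uniqueness.}
Suppose that also $\psi=r'\cdot\sigma'_*$ with $\sigma':K\to\BF$. For $t\in K\setminus k$, the pair $(\varphi(t),\varphi(1-t))$ is both $r$-standard and $r'$-standard. So $r'/r\in p^\BZ$ by Lemma~\ref{uniq}(ii). After composing $\sigma'$ with a power of Frobenius, we may assume that $r'=r$. Then $\sigma'(t)=\sigma(t)$ for all $t\in K\setminus k$ by Lemma~\ref{uniq}(i), and hence $\sigma'=\sigma$.

\vskip2mm
\noindent{\it Descent.}
Any $\tau\in\Aut(\BF/L)$ acts trivially on $L^\times_\BQ$, so $\psi=r\cdot(\tau\sigma)_*$. By uniqueness $\tau\sigma=\sigma$. The fixed field of $\Aut(\BF/L)$ is $L^\perf$, and therefore $\sigma(K)\subset L^\perf$.
\end{proof}

\section{Reconstruction of fields}\label{s:app}
In this section we deduce Theorem~\ref{thmA} and its corollaries.

\subsection{Proof of Theorem~\ref{thmA}}

\begin{proof}
By Corollary~\ref{K2} we have $\CK_2(L)\simeq\CK_2(K)\neq0$, and so $\delta(L)\geq2$. As noted in the proof of that corollary, $K^\times_\BQ$ and $L^\times_\BQ$ then each contain non-zero elements $A,B$ with $\cl(A)\neq\cl(B)$. Thus $\psi$ and $\psi^{-1}$ are injective Steinberg maps satisfying \eqref{nd}.

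By Theorem~\ref{thmS}, $\psi=r\cdot\sigma_*$ and $\psi^{-1}=r'\cdot\sigma'_*$. The embeddings extend uniquely to $\sigma:K^\perf\to L^\perf$ and $\sigma':L^\perf\to K^\perf$. Apply the uniqueness in Theorem~\ref{thmS} to the identity map $rr'\cdot(\sigma\sigma')_*$ of $L^\times_\BQ$. It shows that $\sigma\sigma'$ is the identity or a power of Frobenius. So $\sigma$ is surjective. The uniqueness of $(r,\sigma)$ is part of Theorem~\ref{thmS}.
\end{proof}

\subsection{Complements}

\subsubsection{Classification}
\begin{proof}[Proof of Corollary~\ref{corCl}]
If $\delta(K)=0$, then $\CK_*(K)=\BQ$. If $\delta(K)=1$, then $K$ is countable and contains a global field. In this case $\CK_1(K)$ has countably infinite dimension, and $\CK_n(K)=0$ for $n\geq2$ by Corollary~\ref{K2}. This determines $\CK_*(K)$ whenever $\delta(K)\leq1$, and the two cases give non-isomorphic algebras. If one of the two fields has Kronecker dimension at least two, we apply Theorem~\ref{thmA}.
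\end{proof}

\subsubsection{Automorphisms}
\begin{proof}[Proof of Corollary~\ref{corAut}]
A pair $(r,\sigma)$ acts on $\CK_n(K)=\CK_n(K^\perf)$ as $r^n$ times the map induced by $\sigma$. Part (a) is then Theorem~\ref{thmA} with $L=K$.

For (b), suppose that $r\cdot\sigma_*$ fixes the classes of $t$ and $1-t$. Lemma~\ref{uniq} gives $r=1$ and $\sigma(t)=t$. An automorphism of $\ov{\BQ}(t)$ preserves $\ov{\BQ}$, so those fixing $t$ form the group $\Gal(\ov{\BQ}/\BQ)$.
\end{proof}

\subsubsection{Integer coefficients}
\begin{proof}[Proof of Corollary~\ref{corInt}]
Tensoring with $\BQ$ gives a map $\psi=r\cdot\sigma_*$ as in Theorem~\ref{thmA}. It carries the image of $K^\times$ onto the image of $L^\times$. In characteristic zero, $\sigma$ is the desired isomorphism.

In characteristic $p>0$, use a power of Frobenius to arrange that $r=m/n$ with $m$ and $n$ prime to $p$. Identify $K^\perf$ with $L^\perf$ via $\sigma$. For $a\in L^\times$, there are $b\in K^\times$ and a root of unity $\zeta\in K^\perf$ with $a^n=\zeta b^m$. The roots of unity of $K^\perf$ lie in $K$, so $a^n\in K$. Also $a^{p^e}\in K$ for some $e\geq0$, and hence $a\in K$. Thus $L\subset K$, and the reverse inclusion holds by symmetry.
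\end{proof}

\end{document}
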